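# POISSON LIMITS FOR STRETCHED POINT PROCESSES WITHOUT MIXING RATES, AND THE LINEAR BOLTZMANN EQUATION

Claude

*Autonomous unpublished manuscript*

A stationary point process is stretched in some directions and compressed in the others, so that volume is preserved. Ellis (1986) and Schuhmacher (2005) obtained a Poisson limit from an orderliness condition and a mixing rate. We show that neither is needed when the axes are oriented at random. The limit is Poisson, for almost every single realization, whenever the conditional intensity given the tail events of zero entropy has no atoms. This covers every simple process of finite intensity that has a trivial tail or completely positive entropy, as well as Gibbs processes at arbitrary activity. Mixing in the sense of ergodic theory is not sufficient. As an application, we derive the linear Boltzmann equation for the hard sphere Lorentz gas in almost every realization of any of these processes. Marklof and Strömbergsson had predicted this for Gibbs, determinantal and cluster processes.

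## 1. Introduction

Fix integers $D_1,D_2\ge1$, put $D=D_1+D_2$, and write points of $\mathbb R^D$ as $(\mathbf s,\mathbf t)\in\mathbb R^{D_1}\times\mathbb R^{D_2}$. For $T\ge3$ let
$$r:=T^{-1/D_1},\qquad R:=T^{1/D_2},\qquad N:=R^D,\qquad \theta_T(\mathbf s,\mathbf t):=(\mathbf s/r,\ \mathbf t/R).$$
The pre-image of a fixed cube under $\theta_T$ is a slab of constant volume, with thickness of order $r$ and extent of order $R$.

Ellis (1986) proved that a point process $\xi$ looks Poisson in such a slab if it is orderly in the stretched directions and mixes fast enough in the compressed ones. Schuhmacher (2005) obtained explicit error bounds by Stein's method. Their results leave open which property of $\xi$ is responsible for the limit. Some disorder is necessary, since a lattice remains a lattice. For fixed axes, even finite range dependence is not enough: give each point of a Poisson process a twin at unit distance in a compressed direction. This second obstruction disappears when the axes are turned. We therefore study the *view from $x$ in orientation $\Gamma\in SO(D)$*,
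$$\xi_{x,\Gamma}:=\theta_T\Gamma\big((\xi\setminus\{x\})-x\big).$$
Simple point measures are identified with their supports throughout.

For $D_2=1$, the view is what a particle sees among scatterers of radius $r$ centered at the points of $\xi$. Its limit governs the Boltzmann–Grad limit of the Lorentz gas. For Poisson scatterers, the linear Boltzmann equation was derived by Gallavotti (1969) on average, and by Boldrighini, Bunimovich and Sinai (1983) for almost every realization. Spohn (1978) treated other random scatterers under assumptions on their correlation functions of all orders. For lattices the equation fails [Marklof and Strömbergsson (2011)]. Marklof and Strömbergsson (2024) built a general theory on the hypothesis that the views converge, and verified it for Poisson realizations, periodic sets and a class of quasicrystals. In their Section 5.6 they pose the problem for Gibbs, determinantal and cluster processes, where they expect Poisson views and the linear Boltzmann equation. Related questions for line processes and free particles, including the role of conditional intensities and a lattice counterexample, go back to Kallenberg (1977, 1978).

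We prove a Poisson limit (Theorem 2.A) and the Boltzmann–Grad limit (Theorem 3.A) under one qualitative condition, which all these classes satisfy. No moment beyond the first is assumed, and correlation functions need not exist. Unlike Schuhmacher, we obtain no rate of convergence, and we treat only stationary processes and volume preserving maps.

We write $\lambda^D$ or $|\cdot|$ for Lebesgue measure, $d\Gamma$ for Haar probability measure, and $B(\rho)$ for the ball of radius $\rho$ about the origin. Of the distance $d_2$ [Barbour, Holst and Janson (1992), Section 10.2] we use only that it metrizes convergence in distribution of point processes on a compact cube. The two conditions are as follows.

**Condition 1** (Stationarity). The process $\xi$ is simple, stationary, almost surely nonempty, and of finite intensity.

By the ergodic theorem there is then a sample intensity $\ell=\ell(\xi)\in(0,\infty)$ such that, almost surely,
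$$N^{-1}\xi(RC)\to\ell\,|C|\quad\text{for every box }C.\tag{1.1}$$

An event $E$ has *zero entropy* if the stationary field $(1_E(\xi-z))_{z\in\mathbb Z^D}$ has entropy rate zero. Let $\Pi$ be the $\sigma$-field generated by the events of zero entropy in the tail field $\bigcap_n\sigma(\xi|_{B(n)^c})$. A *$\delta$-cell* is a cube $\delta(z+[0,1)^D)$ with $z\in\mathbb Z^D$, and we always take $1/\delta\in\mathbb N$.

**Condition 2** (No predictable points). With the maximum taken over the $\delta$-cells in $[0,1)^D$,
$$\alpha(\delta):=\mathbb E\max_C\mathbb E[\xi(C)\mid\Pi]\to0\quad\text{as }\delta\to0.$$

Equivalently, the random measure $\mathbb E[\xi\mid\Pi]$ has no atoms. This is automatic if $\Pi$ is trivial. The condition allows long range order, provided that this order does not single out exact positions at which points occur with positive probability.

## 2. The main results

Section 2.1 outlines the method. Section 2.2 states the results and deduces them from a deterministic theorem, which is proved in Section 2.3.

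### 2.1. The approach

A Poisson process looks the same from one of its points as from an arbitrary location, and this property characterizes it. We therefore compare the views from these two kinds of center.

Let $P\subset\mathbb R^D$ be *$h$-separated*, meaning that distinct points are at least $h$ apart. For $A\subset P$, let $A^x$ be $A$ without the point, if there is one, at distance less than $h/4$ from $x$. Let $\mathcal F$ be the set of continuous, compactly supported $f:\mathbb R^D\to[0,1/4]$. For $f\in\mathcal F$ and continuous $a:SO(D)\to[-1,1]$, define the *score*
$$S_P(x):=\int a(\Gamma)\exp\Big(-\sum_{z\in P^x}f(\theta_T\Gamma(z-x))\Big)\,d\Gamma .$$
Given a length $L$, a bar denotes averaging over the cubes of the grid $L\mathbb Z^D$.

The proof rests on three facts about the set where $S_P$ differs noticeably from $\bar S_P$.

1. It meets only $O(N)$ $\delta$-cells, with a constant independent of $\delta$. This is an almost orthogonality estimate in the tradition of Córdoba (1977).
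2. It can essentially be described with $o(N)$ bits, by recording sparse samples of $P$.
3. Under Condition 2, a set with these two properties contains only a small fraction of the points of $\xi$.

For the second fact, the idea of compressing by a random sample comes from Katz and Trevisan (2000). The form of the conclusion is modeled on the containers of Balogh, Morris and Samotij (2015) and Saxton and Thomason (2015). The difficulty is that a sampled point costs about $\log T$ bits, while samples of density $o(1/\log T)$ are too sparse for our estimates of void probabilities. We split $P$ into a part whose points are cheap to record and a part for which finitely many moments suffice.

Two elementary bounds are used repeatedly. Put $k(z):=\min\{1,(r/|z|)^{D_1}\}$ and let $W=\{|\mathbf s|\le M,\ |\mathbf t|\le u\}$. For large $T$,
$$\int 1\{\theta_T\Gamma z\in W\}\,d\Gamma\le C_M\,k(z)\,1\{|z|\le2uR\}.\tag{2.1}$$
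Summing over dyadic shells and using $r^{D_1}=R^{-D_2}$ gives
$$\sum_{z\in P^x,\ |z-x|\le\rho}k(z-x)\le C_h(\rho/R)^{D_2}.\tag{2.2}$$
Hence the mean number of points of $\theta_T\Gamma(P^x-x)$ in $W$ is $O(u^{D_2})$, uniformly in $x$ and $P$. In particular, $S_P$ changes by a uniformly small amount if $f$ is changed slightly within a fixed compact set, or is changed only close to $\{\mathbf t=0\}$.

For $g=(y,\Gamma)\in\mathbb R^D\times SO(D)$ we write
$$gx:=\theta_T\Gamma(x-y),\qquad dg:=dy\,d\Gamma,\qquad A[g]:=\sum_{z\in A}f(gz).$$
Since $\det\theta_T=1$, we have $\int\psi(gx)\,dg=\int\psi$ for every $x$ and every integrable $\psi$.

### 2.2. The Poisson limit

#### 2.2.1. Results

**Theorem 2.A.** *Assume Conditions 1 and 2. For almost every realization of $\xi$ there are Borel sets $\mathcal E_T\subset\mathbb R^D$ such that the following hold for every $M>0$.*

(a) *$|\mathcal E_T\cap B(MR)|+\xi(\mathcal E_T\cap B(MR))=o(N)$.*

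(b) *For every random rotation $\Gamma$ with absolutely continuous law and every compact cube $J$,*
$$\sup_{x\in B(MR)\setminus\mathcal E_T}d_2\big(\mathcal L(\xi_{x,\Gamma}|_J),\ \mathrm{Po}(\ell\lambda^D|_J)\big)\to0\quad\text{as }T\to\infty.$$

*In (b) the realization is fixed and only $\Gamma$ is random.*

**Corollary 2.B** (Classes of processes). *Under Condition 1, each of the following implies Condition 2, and hence the conclusion of Theorem 2.A.*

(a) *The tail field of $\xi$ is trivial.*

(b) *The process has completely positive entropy, that is, every event of zero entropy has probability 0 or 1.*

(c) *The process is Gibbs, in the sense that for some $\varphi\ge0$ and all measurable $H\ge0$,*
$$\mathbb E\sum_{x\in\xi}H(x,\xi\setminus\{x\})=\mathbb E\int H(x,\xi)\,\varphi(x,\xi)\,dx .$$

Case (a) includes determinantal processes with Hermitian kernels [Osada and Osada (2018), Lyons (2018)]. Case (b) includes every equivariant function of an i.i.d. field on $\mathbb Z^D$, because such a field has no nontrivial factor of zero entropy [Ornstein and Weiss (1987)]. Poisson cluster processes and Matérn hard core processes are examples. Case (c) requires no uniqueness of the Gibbs measure.

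The next statement concerns fixed axes, as in the work of Ellis and Schuhmacher.

**Corollary 2.C** (Fixed axes). *If $\xi$ is ergodic and satisfies Conditions 1 and 2, then for every compact cube $J$,*
$$\int d_2\big(\mathcal L((\theta_T\Gamma\xi)|_J),\ \mathrm{Po}(\ell\lambda^D|_J)\big)\,d\Gamma\to0,$$
*where the law is now taken over $\xi$.*

**Proposition 2.D** (Mixing is not enough). *There is a process satisfying Condition 1 that is mixing under translations, and whose views do not converge to a homogeneous Poisson process of positive intensity for any choice of centers and orientations.*

The deterministic result behind Theorem 2.A is the following.

**Theorem 2.E** (Containers). *Fix $h,M,c>0$, $f$ and $a$. There is a constant $K$ with the following property. Fix $\delta$, take $L=\delta^{2D}R$, and put*
$$\mathcal D_P:=\{x\in B(MR):|S_P(x)-\bar S_P(x)|>c\}.$$
*For large $T$ there is a family $\mathcal Y_T$ of $e^{o(N)}$ sets, each a union of at most $KN$ $\delta$-cells, such that for every $h$-separated $P$:*

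(a) *$|\mathcal D_P|\le K\delta^DN$;*

(b) *some $Y\in\mathcal Y_T$ contains all but at most $cN$ points of $P\cap\mathcal D_P$.*

#### 2.2.2. Proofs

Condition 2 enters only through the following lemma. Its proof conditions on a random set of sites, a device related to the random past of Kieffer (1975).

**Lemma 2.F.** *Fix $K,M,c>0$ and let $\delta$ be sufficiently small. For $T\in\mathbb N$, let $\mathcal Y_T$ be a nonrandom family of $e^{o(N)}$ sets, each a union of at most $KN$ $\delta$-cells. With probability at least $1-c$, for all large $T$ and all $Y\in\mathcal Y_T$, at most $cN$ unit cells meeting $B(MR)$ contain a point of $\xi\cap Y$.*

*Proof.* Let $\gamma>0$, to be chosen below, and suppose $\alpha(\delta)<\gamma$. Let $X_z$ be the vector of indicators showing which $\delta$-cells of $z+[0,1)^D$ are occupied. Take i.i.d. uniform labels $U=(U_z)$, independent of $\xi$. Put $Z^p_z=X_z$ if $U_z\le p$, and $Z^p_z=*$ otherwise. By reverse martingale convergence,
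$$q_p:=\mathbb E[X_0\mid U,(Z^p_z)_{z\ne0}]$$
converges in $L^2$ to some $q_0$ as $p\downarrow0$.

We claim that $q_0$ is $\Pi$-measurable up to null sets. Define $q_p'$ from an independent set of labels. Conditioning on both sets of data amounts to revealing each site with probability $2p-p^2$. By Pythagoras' theorem,
$$\|q_p-q'_p\|_2\le2\big(\|q_{2p-p^2}\|_2^2-\|q_p\|_2^2\big)^{1/2}\to0 .$$
So $q_0=q_0'$. As the two are conditionally independent given $\xi$, the vector $q_0$ is a function of $\xi$. Since $\xi$ and $U$ are conditionally independent given $Z^p$, it is also a function of $Z^p$, for every $p>0$.

An event in $\sigma(q_0)$ therefore generates a factor of the field $Z^p$. Its entropy rate is at most the entropy of $Z^p_0$, which tends to zero with $p$. Moreover, with positive probability no site in a given ball is revealed. Fixing such labels by Fubini's theorem shows that $q_0$ is almost surely a function of $\xi$ outside that ball. This proves the claim.

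Now $q_0=\mathbb E[X_0\mid q_0]$, so Jensen's inequality gives $\mathbb E\|q_0\|_\infty\le\alpha(\delta)$, where $\|\cdot\|_\infty$ is the largest coordinate. Choose $n$ with $\mathbb E\|q_{1/n}\|_\infty<\gamma$, and color the sites independently and uniformly with $n$ colors. Let $\mathcal G_z$ be generated by the coloring and by those $X_{z'}$ for which $z'$ has the color of $z$ and precedes it lexicographically. The field $\beta_z:=\|\mathbb E[X_z\mid\mathcal G_z]\|_\infty$ is stationary, and $\mathbb E\beta_0<\gamma$ by Jensen's inequality.

Fix $Y\in\mathcal Y_T$. At most $cN/3$ unit cells contain more than $3K/c$ cells of $Y$. For each other unit cell $z$ meeting $B(MR)$, let $I_z$ indicate that it contains a point of $\xi\cap Y$. Then
$$\mathbb E[e^{I_z}\mid\mathcal G_z]\le\exp(6K\beta_z/c).$$
Applying the exponential supermartingale inequality to each color, we get
$$\mathbb P\Big[\sum_z(I_z-6K\beta_z/c)>cN/3\Big]\le n\,e^{-cN/(3n)} .$$
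This is summable over all $Y\in\mathcal Y_T$ and all $T$, so the Borel–Cantelli lemma applies. By the ergodic theorem, $N^{-1}$ times the sum of $\beta_z$ over all unit cells meeting $B(MR)$ converges almost surely to a limit of mean at most $C_M\gamma$. For small $\gamma$, this limit is below $c^2/(18K)$ with probability at least $1-c$. Adding the three contributions proves the lemma. $\square$

*Proof of Theorem 2.A.* Since $\theta_T\theta_{\lfloor T\rfloor}^{-1}$ tends to the identity, we may take $T\in\mathbb N$. Let $P=P_h$ consist of the points of $\xi$ with no other point at distance less than $h$. It satisfies (1.1) with a sample intensity $\ell_h$, and $\ell_h\uparrow\ell$ as $h\downarrow0$. We let $h$, $M$, $f$ and $a$ range over countable dense sets.

*Step 1: the two kinds of center agree.* Apply Theorem 2.E and Lemma 2.F with $c=2^{-j}$ and sufficiently small $\delta_j\downarrow0$. Write $\bar S_P^{\,j}$ for the corresponding averages. A unit cell holds a bounded number of points of $P$, so the Borel–Cantelli lemma gives, almost surely,
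$$\lim_{j\to\infty}\limsup_{T\to\infty}\frac1N\int_{B(MR)}|S_P-\bar S^{\,j}_P|\,d(P+\lambda^D)=0.\tag{2.3}$$
On $B(MR)$, the function $\bar S_P^{\,j}$ is bounded and is constant on each of finitely many cubes $RC$. Combining (2.3) with (1.1), we obtain
$$\frac1N\iint b(x/R,\Gamma)\exp\Big(-\sum_{z\in P^x}f(\theta_T\Gamma(z-x))\Big)\,d\Gamma\,(P-\ell_h\lambda^D)(dx)\to0\tag{2.4}$$
for $b(x,\Gamma)=b_0(x)a(\Gamma)$ with $b_0\in C_c(\mathbb R^D)$. By uniform approximation, (2.4) holds for all $b\in C_c(\mathbb R^D\times SO(D))$ and all $f\in\mathcal F$.

*Step 2: identification of the limit.* For $0\le\sigma\le1$ put
$$\phi_T(\sigma):=\frac1N\int b(y/R,\Gamma)\,e^{-\sigma P[g]}\,dg .$$
Differentiate, and in the term belonging to $x\in P$ substitute $u=gx$ for $y$. This gives
$$-\phi_T'(\sigma)=\int f(u)e^{-\sigma f(u)}\,G_T(u,\sigma)\,du,$$
where
$$G_T(u,\sigma)=\frac1N\sum_{x\in P}\int b\Big(\frac{x-\Gamma^{-1}\theta_T^{-1}u}{R},\Gamma\Big)\exp\Big(-\sigma\sum_{z\in P^x}f(u+\theta_T\Gamma(z-x))\Big)d\Gamma .$$
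For $u=(\mathbf s,\mathbf t)$ we have $R^{-1}\theta_T^{-1}u\to(0,\mathbf t)$. So (2.4) allows us to replace the sum over $x$ by $\ell_h\int dx$, with error $o(1)$. In that integral, replacing $P^x$ by $P$ costs $O(1/T)$, because an omitted point has $\mathbf t$-coordinate $O(1/R)$ in the view. Undoing the substitution yields $G_T(u,\sigma)=\ell_h\phi_T(\sigma)+o(1)$.

All errors are bounded. Using dominated convergence and an integrating factor, we conclude that
$$\phi_T(1)\to\Big(\int b\Big)\exp\Big(-\ell_h\int(1-e^{-f})\Big).$$
This identifies the limit of each value of $\bar S_P^{\,j}$, and (2.3) becomes
$$\frac1N\int_{B(MR)}\Big|S_P-\Big(\int a\Big)e^{-\ell_h\int(1-e^{-f})}\Big|\,d(P+\lambda^D)\to0.\tag{2.5}$$

*Step 3: removal of the separation.* Define $S_\xi(x)$ using $\xi\setminus\{x\}$, and take $h'<h$. Each point of $\xi\setminus P_{h'}$ is at distance at least $h$ from $P_h$. Apply (2.1), and sum over the centers first by means of (2.2). This gives
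$$\limsup_{T\to\infty}\frac1N\int_{B(MR)}|S_\xi-S_{P_{h'}}|\,d(P_h+\lambda^D)\le C_h(\ell-\ell_{h'}).$$
The centers in $\xi\setminus P_h$ contribute $O(\ell-\ell_h)$, with a constant independent of $h$. Letting $h'\to0$ and then $h\to0$ proves (2.5) with $\xi$ and $\ell$ in place of $P$ and $\ell_h$.

A diagonal argument now gives sets $\mathcal E_T$ that satisfy (a), off which each of our countably many scores converges uniformly on every $B(MR)$. Approximation in $L^1$ extends this to all densities of $\Gamma$. Approximation from above and below extends it to all $f\in\mathcal F$ with $f\le1/8$. Thus, for any centers $x_T\in B(MR)\setminus\mathcal E_T$ and any nonnegative $f\in C_c(\mathbb R^D)$, the Laplace transform of $\int f\,d\xi_{x_T,\Gamma}$ converges to its Poisson counterpart on an interval $[0,\sigma_0]$. This implies convergence in distribution of the point processes, and (b) follows. $\square$

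*Proof of Corollary 2.B.* In cases (a) and (b), $\Pi$ is trivial. In case (c), tail events are unaffected by deleting a point, so $\mathbb E[\xi(C)\mid\Pi]=\mathbb E[\int_C\varphi(x,\xi)\,dx\mid\Pi]$. Hence $\alpha(\delta)\le\mathbb E\max_C\int_C\varphi(x,\xi)\,dx$, which tends to zero by dominated convergence. $\square$

*Proof of Corollary 2.C.* Let $\eta\sim\mathrm{Po}(\ell\lambda^D)$. Theorem 2.A and stationarity show that $\theta_T\Gamma\xi$ converges in distribution to $\eta$ when $\Gamma$ is Haar distributed and independent of $\xi$. Let $\Phi(\zeta)=\exp(-\int f\,d\zeta)$, and let $\Phi_n$ be its average over translations in $[0,n]^D$. Since $\theta_T\Gamma\xi$ is stationary for each fixed $\Gamma$,
$$\int|\mathbb E\Phi(\theta_T\Gamma\xi)-\mathbb E\Phi(\eta)|\,d\Gamma\le\int\mathbb E|\Phi_n(\theta_T\Gamma\xi)-\mathbb E\Phi(\eta)|\,d\Gamma\to\mathbb E|\Phi_n(\eta)-\mathbb E\Phi(\eta)| .$$
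The right side tends to zero as $n\to\infty$, because $\eta$ is ergodic. Countably many $f$ determine convergence in distribution, so the bounded integrand in the corollary tends to zero in Haar measure. $\square$

*Proof of Proposition 2.D.* We use the limit process of the multidimensional Farey sequence [Marklof (2013)]. Let $\Lambda\subset\mathbb R^D\times\mathbb R$ be a Haar random lattice of covolume one, and put
$$\xi=\{\mathbf p/q:(\mathbf p,q)\in\Lambda\text{ primitive},\ 0<q\le1\}.$$
Siegel's mean value formula gives finite positive intensity. Translation by $\mathbf b$ is induced by the map $(\mathbf p,q)\mapsto(\mathbf p+q\mathbf b,q)$. So $\xi$ is stationary, and it is mixing by the theorem of Howe and Moore (1979).

The determinant of $D+1$ vectors of $\Lambda$ is an integer. Consequently no $D+1$ points of $\xi$ span a simplex with volume in $(0,1/D!)$, and the same holds for every view. The configurations that contain such a simplex form an open set of Poisson probability one. $\square$

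### 2.3. The construction of the containers

For $\psi\in C_c^1(\mathbb R^D)$ and $F\in L^2(dg)$, put $\mathcal R_\psi F(x):=\int\psi(gx)F(g)\,dg$.

**Lemma 2.G** (Almost orthogonality). *Let $1\le L\le R$, and let $X$ be a finite set with at most $n$ points in each unit cell. Put $e(X):=\max_{x\in X}\sum_{z\in X,\,|z-x|\le1}k(z-x)$. Then*
$$\sum_{x\in X}\big|\mathcal R_\psi F(x)-\overline{\mathcal R_\psi F}(x)\big|^2\le C_\psi\big(e(X)+n\sqrt{L/R}\big)\|F\|_2^2 .$$

*Proof.* Let $\psi_x(g)=\psi(gx)$ and $\chi(v)=\int\psi(u)\psi(u+v)\,du$. Then $\langle\psi_x,\psi_z\rangle=\Psi(z-x)$, where $\Psi(z)=\int\chi(\theta_T\Gamma z)\,d\Gamma$. The function $\Psi$ is radial, and $z\cdot\nabla\Psi(z)$ has the same form, with $v\cdot\nabla\chi(v)$ in place of $\chi(v)$. By (2.1),
$$|\Psi(z)|+|z|\,|\nabla\Psi(z)|\le Ck(z)\,1\{|z|\le CR\}.\tag{2.6}$$

Let $u_x$ be $\psi_x$ minus the average of $\psi_{x'}$ over the $L$-cube containing $x$. The sum in the lemma is $\sum_x\langle F,u_x\rangle^2$. It is at most $\|F\|_2^2$ times the norm of the Gram matrix of the $u_x$, so it suffices to bound $\sum_{z\in X}|\langle u_x,u_z\rangle|$ for each $x$.

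If $|z-x|\ge4\sqrt D L$, the gradient bound gives $|\langle u_x,u_z\rangle|\le CLk(z-x)/|z-x|$. A dyadic shell of radius $\rho\le CR$ thus contributes at most $Cn(L/\rho)(\rho/R)^{D_2}\le CnL/R$. Larger shells contribute nothing, so the total is at most $Cn\sqrt{L/R}$.

There are at most $CnL^D$ remaining points $z$. For each of them, $\langle u_x,u_z\rangle$ is $\Psi(z-x)$ plus three signed averages of $\Psi$, each of size $O((r/L)^{D_1})$. These points contribute at most $Ce(X)+Cn(L/R)^{D_2}$. $\square$

*Proof of Theorem 2.E.* Put $\gamma=c/11$.

*Step 1: smoothing and rounding.* Discard the points of $P$ outside $B(CR)$, which do not affect the scores in question. Replace $f$ by a $C^1$ member of $\mathcal F$ that vanishes near $\{\mathbf t=0\}$. Choose a probability density $\psi\in C^1_c$ whose support is so close to the origin that its $\mathbf t$-projection is disjoint from that of $\operatorname{supp}f$. Round the points of $P$ to the grid
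$$\mathbb G:=(r/\log T)\,\mathbb Z^D\cap B(CR),$$
which has $T^{O(1)}$ points. From now on $P$ denotes the rounded set, which is $h/2$-separated. Define
$$S(x):=\int\psi(gx)\,a(\Gamma)\,e^{-P[g]}\,dg .$$
By the condition on the supports, $P$ may be replaced here by $P^x$ when $T$ is large.

Rounding moves the points of a view by $O(1/\log T)$. By (2.1) and (2.2), we can therefore choose the new $f$ and $\psi$, independently of $\delta$, so that the original score at $x$ is within $\gamma$ both of $S(x)$ and of $S$ at the rounded position of $x$. Only $o(N)$ points change their $L$-cube under rounding. It thus suffices to treat the set where $|S-\bar S|>9\gamma$, provided that we add all neighboring cells to each container at the end.

In the relevant region, $S=\mathcal R_\psi F$ with $\|F\|_2^2\le CN$. If $X$ is $\delta$-separated, then $e(X)\le2$ for large $T$, and we may take $n=O(\delta^{-D})$. Since $\sqrt{L/R}=\delta^D$, Lemma 2.G gives
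$$\sum_{x\in X}|S(x)-\bar S(x)|^2\le CN\quad\text{for every $\delta$-separated }X\subset B(2MR),\tag{2.7}$$
with $C$ independent of $\delta$. Integrating (2.7) over the translates of $\delta\mathbb Z^D$ proves (a). Splitting the $\delta$-cells into $2^D$ parity classes shows also that
$$\{x\in B(2MR):|S(x)-\bar S(x)|>\gamma\}\ \text{ meets at most }CN/\gamma^2\ \ \delta\text{-cells}.\tag{2.8}$$

To prove (b), we attach to $P$ a *record* that takes only $e^{o(N)}$ values, and construct the container from the record alone. Put
$$p:=(\log T)^{-2},\qquad p':=(\log T)^{-1/3}.$$
There are $e^{o(N)}$ subsets of $\mathbb G$ of size $O(pN)$, so a bounded number of such subsets may be included in the record.

*Step 2: splitting $P$.* Fix an integer $m$, to be chosen in Step 3, and put $w(g):=e^{-pP[g]}$. We construct sets $P=B_1\supset B_2\supset\dots\supset B_{2m}$. Given $B_j$, define
$$F_j(g):=w(g)B_j[g]^j,\qquad \mu_j:=\frac1N\int F_j\,dg,\qquad U_j:=\mathcal R_fF_j,$$
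$$V_j(x):=\int f(gx)\,e^{-pP^x[g]}\,B_j^x[g]^j\,dg .$$
Then $V_j\le2U_j$, $F_j\le C_jp^{-j}$ and $\mu_1\le C$. In this step only, bars denote averages over cubes of side $\sqrt R$.

By Lemmas A.A and A.B, there are subsets of $B_j$ and of $P\setminus B_j$, each of size $O(pN)$, which determine a function $\tilde V_j$ with $|\tilde V_j-V_j|\le1$ on $\mathbb G$. Record these subsets. Record also the $O(\sqrt N)$ values of $\lceil\bar U_j\rceil$, each of which is $O(p^{-j})$. The record then determines
$$\mathcal C_j:=\{x\in\mathbb G:\tilde V_j(x)>2\lceil\bar U_j(x)\rceil+3\}.$$
Put $B_{j+1}:=B_j\setminus\mathcal C_j$. By construction,
$$U_j-\bar U_j>1\ \text{ on }\mathcal C_j,\qquad V_j\le2\bar U_j+6\ \text{ on }\mathbb G\setminus\mathcal C_j .\tag{2.9}$$

For $x\in B_{j+1}$, the bound $f\le1/4$ gives
$$B_{j+1}[g]^j\le B_{j+1}^x[g]^j+\tfrac j4B_{j+1}[g]^{j-1}.$$
Multiply by $f(gx)w(g)$, integrate, and sum over $x\in B_{j+1}$. This yields
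$$N\mu_{j+1}\le\sum_{x\in B_{j+1}}V_j(x)+\tfrac j4N\mu_j .$$
Since $P$ is separated, $\sum_{x\in P}\bar U_j(x)\le C\int U_j=CN\mu_j\int f$. With (2.9) we get $1+\mu_{j+1}\le(C+j/4)(1+\mu_j)$, where $C$ does not depend on $j$. Hence
$$\mu_{j}\le C\,3^{-j}j!\qquad(1\le j\le2m).\tag{2.10}$$

Next we show that $\mathcal C_j$ is sparse. Call a unit cell *heavy* if it contains at least $n$ points of $\mathcal C_j$, and let $X$ consist of exactly $n$ such points from each heavy cell. As $X\subset\mathbb G$, summing $k$ over the $O(n)$ nearest grid points gives $e(X)\le C(\log T)^{D_1}n^{D_2/D}$. Also $\|F_j\|_2^2\le C_jp^{-j}N$. By (2.9) and Lemma 2.G, the number of heavy cells is at most
$$C_j\,p^{-j}N\big((\log T)^{D_1}n^{-D_1/D}+R^{-1/4}\big).$$
Take $n=\lceil(\log T)^{b}\rceil$ with $b=b(m)$ large. Then this number is at most $pN$ for every $j<2m$. Record all points of $P$ that lie in a cell which is heavy for some $j$.

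Put $B:=B_{2m}$ and $A:=P\setminus B$. Since $A\subset\bigcup_j\mathcal C_j$, the record now determines a set of $O(nN)$ grid points that contains $A$. Given the record, a subset of $A$ of size $O(p'N)$ can therefore be chosen in at most
$$\exp\big(O(p'N\log(n/p'))\big)=e^{o(N)}\tag{2.11}$$
ways.

*Step 3: reconstruction of the score.* For $u,v\ge0$, Taylor's formula gives
$$\Big|e^{-u-v}-\sum_{j<m}\frac{(p-1)^j}{j!}\,e^{-u-pv}v^j\Big|\le\frac{e^{-u-pv}v^m}{m!}.\tag{2.12}$$
We use this with $u=A[g]$ and $v=B[g]$. The resulting error in $S(x)$ is at most
$$\varrho(x):=\frac1{m!}\int\psi(gx)\,e^{-A[g]-pB[g]}\,B[g]^m\,dg .$$
By (2.6) and (2.2), $\|\sum_{x\in P}\psi_x\|_2^2\le CN$. Since $e^{-A[g]-pB[g]}\le w(g)\le1$, the Cauchy–Schwarz inequality and (2.10) give
$$\sum_{x\in P}\varrho(x)\le\frac{CN\sqrt{\mu_{2m}}}{m!}\le C(2/3)^mN .$$
Choose $m$ so large that $\varrho\le\gamma$ at all but $\gamma N$ points of $P$.

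By Lemmas A.A and A.B, there are a subset of $A$ of size $O(p'N)$ and a subset of $B$ of size $O(pN)$ that determine the integrals of all the terms $e^{-u-pv}v^j$ in (2.12), uniformly on $\mathbb G$ and up to $o(1)$. Record these two subsets, which is affordable by (2.11). Record also the finitely many values of $\bar S$, rounded to within $\gamma$; call the result $\hat S$.

The record takes $e^{o(N)}$ values. It determines functions $\tilde S$ and $\tilde\varrho$ such that, on $\mathbb G\cap B(2MR)$,
$$|S-\tilde S|\le\varrho+\gamma,\qquad|\varrho-\tilde\varrho|\le\gamma,\qquad|\bar S-\hat S|\le\gamma .$$
Let $\mathcal Z$ be the set of these grid points at which $|\tilde S-\hat S|-\tilde\varrho>4\gamma$. On $\mathcal Z$ we have $|S-\bar S|>\gamma$, so by (2.8) it meets at most $CN/\gamma^2$ $\delta$-cells. Conversely, $\mathcal Z$ contains every grid point of $B(2MR)$ with $|S-\bar S|>9\gamma$ and $\varrho\le\gamma$. The cells meeting $\mathcal Z$, together with their neighbors, form the required container. $\square$

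## 3. Applications

### 3.1. The Lorentz gas

Take $D_2=1$, so that $R=r^{-(D-1)}$. Place a ball of radius $r$ at each point of $\xi$. A particle $X(t)$ moves at unit speed and is reflected elastically at the balls. Any convention may be used if it starts inside a ball or its motion becomes undefined.

For a unit vector $v$ and an impact vector $b\perp v$ with $|b|<1$, the normal at the collision and the outgoing velocity are
$$\omega(v,b)=b-\sqrt{1-|b|^2}\,v,\qquad v'(v,b)=(2|b|^2-1)v+2\sqrt{1-|b|^2}\,b .$$
The map $b\mapsto v'(v,b)$ is a diffeomorphism onto $S^{D-1}\setminus\{v\}$.

The *Boltzmann flight* moves at unit speed. At rate $\ell$ times the volume of the unit ball of $\mathbb R^{D-1}$, its velocity jumps from $v$ to $v'(v,b)$ with $b$ uniform. Its density $u$ solves the linear Boltzmann equation
$$(\partial_t+v\cdot\nabla_q)u(t,q,v)=\ell\int_{b\perp v,\ |b|<1}\big[u(t,q,v'(v,b))-u(t,q,v)\big]\,db .$$

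**Theorem 3.A.** *Assume Conditions 1 and 2. Almost every realization of $\xi$ has the following property. Let $(Q,V)$ have any absolutely continuous law on $\mathbb R^D\times S^{D-1}$, and start the particle at $RQ$ with velocity $V$. As $r\to0$, the process $(R^{-1}X(Rt),\dot X(Rt))_{t\ge0}$ converges in distribution, in the Skorokhod topology, to the Boltzmann flight started at $(Q,V)$.*

The passage from views to trajectories follows the strategy of Marklof and Strömbergsson (2011, 2024). Because our exceptional sets depend on $T$, we give a direct proof.

*Proof.* Fix a realization as in Theorem 2.A, and let $\eta,\eta_0,\eta_1,\dots$ be independent Poisson processes of intensity $\ell$. By approximation in total variation, we may assume that $(Q,V)$ has a bounded density with compact support.

Put $\kappa=r/R$, let $\pi_v$ be the projection onto $v^\perp$, and define $\Theta_vz=r^{-1}\pi_vz+R^{-1}\langle z,v\rangle v$. If $\Gamma v$ is the last coordinate vector, then $\Theta_v=\Gamma^{-1}\theta_T\Gamma$. Theorem 2.A holds for every absolutely continuous law of $\Gamma$, so the limiting view is independent of $\Gamma$. As $\eta$ is isotropic,
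$$\Theta_v\big((\xi\setminus\{x_T\})-x_T\big)\xrightarrow{\ \mathcal D\ }\eta\tag{3.1}$$
whenever $v$ has an absolutely continuous law, $x_T\notin\mathcal E_T$ and $|x_T|=O(R)$. The limit is independent of $v$.

Set $x_0=RQ$, $v_0=V$ and $\omega_0=0$. Let the $i$th collision occur at $x_i+r\omega_i$ with $x_i\in\xi$, after a flight of length $R\tau_i$, and with outgoing velocity $v_i$. Then
$$b_{i+1}=\pi_{v_i}\Big(\omega_i-\frac{x_{i+1}-x_i}{r}\Big),\qquad\omega_{i+1}=\omega(v_i,b_{i+1}),\qquad v_{i+1}=v'(v_i,b_{i+1}).\tag{3.2}$$
Put $\zeta_i=\Theta_{v_i}((\xi\setminus\{x_i\})-x_i)$. We shall prove that, for every $n\ge1$,
$$Z_T:=(Q,V,\zeta_0,\dots,\zeta_{n-1})\xrightarrow{\ \mathcal D\ }Z:=(Q,V,\eta_0,\dots,\eta_{n-1}),\tag{3.3}$$
with the $\eta_i$ independent of $(Q,V)$.

*Why (3.3) suffices.* In the coordinates of $\zeta_i$, the balls are ellipsoids of transversal radius 1 and thickness $2\kappa$. In the limit $\kappa=0$, the next collision is with the point of least positive height $\langle\cdot,v_i\rangle$ in the cylinder of radius 1 about the line $\pi_{v_i}\omega_i+\mathbb Rv_i$. Call $Z$ *regular* if at every stage this point exists and is unique, no point has height zero, and no point lies on the boundary of the cylinder.

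The variable $Z$ is almost surely regular. If $Z_T$ tends to a regular value, then the first $n$ collisions exist for large $T$ and their data converge. For Poisson input, the limiting rule gives independent exponential flight times and uniform impact vectors. So (3.3) implies the theorem.

For $n=1$, (3.3) follows from (3.1), since $\mathbb P[RQ\in\mathcal E_T]\to0$. Assume that it holds for some $n$.

*The center $x_n$ is not exceptional.* By Liouville's theorem, the initial conditions whose $n$th collision is with a given ball and occurs before time $Rt$ have measure at most $Cr^{D-1}Rt=Ct$. The density of $(RQ,V)$ is $O(1/N)$, and $\tau_1+\dots+\tau_n$ is tight. Theorem 2.A(a) therefore gives $\mathbb P[x_n\in\mathcal E_T]\to0$.

We may argue along subsequences and use Skorokhod's representation. We thus assume that, almost surely, $Z_T\to Z$ with $Z$ regular, and $x_n\notin\mathcal E_T$ for large $T$. Fix such an outcome.

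*Perturbation of the initial velocity.* Replace $V$ by $\exp(\kappa^n\Omega)V$, where $\Omega$ is a skew symmetric matrix with $|\Omega|\le\varepsilon$. Keep $x_0,\dots,x_n$ fixed, and define $b_i^\Omega,\omega_i^\Omega,v_i^\Omega$ by (3.2). With $y=\omega_i-(x_{i+1}-x_i)/r$, differentiation in $\Omega$ gives
$$db_{i+1}=\pi_{v_i}d\omega_i-\langle b_{i+1},dv_i\rangle v_i-\langle y,v_i\rangle\,dv_i,\qquad -\kappa\langle y,v_i\rangle\to\tau_{i+1}>0 .\tag{3.4}$$

We claim that, for $i<n$, the derivative $\kappa^{i-n}(dv_i,d\omega_i)$ converges uniformly in $\Omega$ to a constant linear map whose first component is onto $v_i^\perp$. For $i=0$ the limit is $\Omega\mapsto(\Omega V,0)$. If the claim holds for $i$, then (3.4) shows that $\kappa^{i+1-n}db_{i+1}$ converges to a constant map onto $v_i^\perp$. If $i+1<n$, then $b_{i+1}^\Omega-b_{i+1}=O(\kappa)$. The chain rule and the invertibility of $\partial_bv'$ then give the claim for $i+1$.

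At the last stage, $b_n^\Omega$ converges in $C^1$ to an affine map whose linear part is onto $v_{n-1}^\perp$. For $\varepsilon<\varepsilon_0(Z)$ its values stay in the open unit ball. Hence $\Omega\mapsto v_n^\Omega$ converges in $C^1$ to a submersion into $S^{D-1}$.

For $i<n$ we also have
$$\|\Theta_{v_i^\Omega}\Theta_{v_i}^{-1}-I\|\le C|v_i^\Omega-v_i|/\kappa\le C(Z)\,\varepsilon .$$
By regularity, after decreasing $\varepsilon_0(Z)$, the perturbed particle really does hit $x_1,\dots,x_n$ in this order when $T$ is large. Its data $Z_T^\Omega$ tend to $Z$, uniformly in $\Omega$, as $T\to\infty$ and then $\varepsilon\to0$.

Now let $\Omega$ be uniform on the ball $|\Omega|\le\varepsilon$. By the inverse function theorem and a local change of variables, the law of $v_n^\Omega$ converges in total variation to an absolutely continuous law. By (3.1), the view $\zeta_n^\Omega$ converges in distribution to $\eta$. For bounded continuous $G$ and $\Phi$, dominated convergence gives
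$$\lim_{\varepsilon\to0}\limsup_{T\to\infty}\big|\mathbb E[G(Z_T^\Omega)\Phi(\zeta_n^\Omega)]-\mathbb EG(Z)\,\mathbb E\Phi(\eta)\big|=0 .$$
The perturbation changes the law of $(Q,V)$ by $o(1)$ in total variation, so $\Omega$ may be dropped from this formula. This is (3.3) for $n+1$. $\square$

### 3.2. Tests based on a stretched window

Schuhmacher (2005), Section 3.2, proposes testing for long range dependence by comparing the stretched pattern with a Poisson process. Corollary 2.C limits what such a test can detect when the expected number of points is fixed and the orientation is typical. For any ergodic process satisfying Conditions 1 and 2, every statistic that is almost surely continuous under the Poisson law has its Poisson limit distribution, however slowly the correlations decay. In this regime, the test can have asymptotic power beyond its size only against processes that violate Condition 2.

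## APPENDIX: ESTIMATES FROM SPARSE SAMPLES

We keep the notation of Section 2.3. Estimating void probabilities from thinned data is a form of lossy population recovery [Moitra and Saks (2013)]. The approximation of a power by Chebyshev polynomials used below is due to Newman and Rivlin (1976).

For $q\in\{p,p'\}$, call a function $H=H_T$ on $\mathbb R_+^2$ *$q$-accessible* if it is uniformly within $o(1)$ of a finite sum
$$\sum_ic_i\,e^{-\alpha_iu-\beta_iv},\qquad 0\le\alpha_i\le4q,\quad0\le\beta_i\le4p,\quad\sum_i|c_i|\le T^{o(1)} .$$

**Lemma A.A.** *For each fixed $j\ge0$, the function $e^{-pu-pv}v^j$ is $p$-accessible, and the function $e^{-u-pv}v^j$ is $p'$-accessible.*

*Proof.* Put $t=p^{j+2}$ and replace $v^j$ by $((1-e^{-tv})/t)^j$. The error is at most $jt\sup_v v^{j+1}e^{-pv}=O(p)$. The absolute values of the coefficients sum to $(2/t)^j$, and the rates in $v$ are at most $p+jt$. This proves the first assertion.

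For the second, let $n=\lceil\log T\rceil$ and $z=e^{-u/n}$. Let $W_n$ be simple random walk and $\mathsf T_i$ the $i$th Chebyshev polynomial. The identity $\cos^n\vartheta=\mathbb E\cos(W_n\vartheta)$ gives
$$e^{-u}=z^n=\mathbb E\,\mathsf T_{|W_n|}(z).$$
Discarding the event $|W_n|>n^{2/3}$ costs at most $2\exp(-n^{1/3}/2)$. This is still $o(1)$ after multiplication by $\sup_v v^je^{-pv}=O(p^{-j})$. The remaining polynomial involves rates in $u$ of at most $n^{-1/3}\le p'$. By the Chebyshev recursion, the absolute values of its coefficients sum to at most $3^{n^{2/3}}=T^{o(1)}$. Multiplying the two approximations finishes the proof. $\square$

**Lemma A.B.** *Let $H$ be $q$-accessible. Let $\phi(x,g)$ be a given function, bounded by a constant and vanishing unless $gx$ lies in a fixed bounded set. For an $h/2$-separated set $P\subset\mathbb G$ and a partition $P=A\cup B$, put*
$$I(x):=\int\phi(x,g)\,H(A^x[g],B^x[g])\,dg .$$
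*There is a rule $(A',B')\mapsto\tilde I$, not depending on $P$ or on the partition, such that some $A'\subset A$ and $B'\subset B$ satisfy*
$$|A'|\le CqN,\qquad|B'|\le CpN,\qquad\max_{\mathbb G}|\tilde I-I|=o(1),$$
*uniformly in $A$ and $B$. The same subsets can serve for any fixed number of pairs $(H,\phi)$.*

*Proof.* Retain the points of $A$ independently with probability $q$, and those of $B$ with probability $p$. For $\alpha\le4q$ and $\beta\le4p$, the product
$$\prod_{z\in(A')^x}\Big(1-\frac{1-e^{-\alpha f(gz)}}q\Big)\prod_{z\in(B')^x}\Big(1-\frac{1-e^{-\beta f(gz)}}p\Big)$$
lies in $[0,1]$, because $f\le1/4$. Its mean is $\exp(-\alpha A^x[g]-\beta B^x[g])$. Insert these products into the sum approximating $H$, and integrate against $\phi$. This defines $\tilde I$, with $\mathbb E\tilde I=I+o(1)$.

By (2.1), changing the status of one point $z\in P^x$ changes $\tilde I(x)$ by at most $T^{o(1)}k(z-x)1\{|z-x|\le CR\}$. On $P^x$ we have $k(z-x)=O(1/T)$. By (2.2), the squares of these bounds therefore sum to at most $T^{-1+o(1)}$. The bounded differences inequality [McDiarmid (1989)] gives
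$$\mathbb P\big[|\tilde I(x)-\mathbb E\tilde I(x)|>T^{-1/4}\big]\le2\exp(-T^{1/2-o(1)}).$$
A union bound covers all $x\in\mathbb G$ and all the pairs $(H,\phi)$. By Markov's inequality, the two size bounds hold with probability at least $1/2$, so suitable subsets exist. $\square$
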